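# Rigid stable Hamiltonian structures: the failure of the h-principle in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

ABSTRACT: In each odd dimension five or more, this paper exhibits a closed manifold with two stable Hamiltonian structures that are homotopic through cohomologous Hamiltonian structures but not through stable ones. The first is obtained from a contact form by concentrating a cohomology class in invariant tubes. The second is locally homogeneous, and its entire stable homotopy class is shown to consist of locally homogeneous flows. This also answers a question of Cardona and Gironella. In dimension five, a single homotopy class of Hamiltonian structures contains infinitely many stable homotopy classes.

A *Hamiltonian structure* on a closed, oriented manifold of dimension $2n+1$ is a closed 2-form $w$ of rank $2n$. A *stable Hamiltonian structure* is a pair $(a,w)$, with $w$ of this sort and $a$ a 1-form, such that $a\wedge w^n>0$ and $\ker w\subset\ker da$. Its *Reeb field* $v$ spans $\ker w$ and has $a(v)=1$. Following Cieliebak and Volkov [CV], all homotopies keep the cohomology class of $w$ fixed. A smooth homotopy through stable pairs is a *stable homotopy*.

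McDuff [Mc] proved the h-principle for Hamiltonian structures: two cohomologous ones are homotopic if and only if they are homotopic as 2-forms of rank $2n$. The study begun in [CV] raises the question whether stable homotopy classes are also determined by such formal data. The answer is no in every dimension above three.

**Theorem 1**: *For each $n\ge2$ there is a closed manifold $Y$ of dimension $2n+1$ with stable Hamiltonian structures $(a_0,w_1)$ and $(a',w')$ that have the following properties.*

- *The forms $w_1$ and $w'$ are cohomologous, and they are homotopic as Hamiltonian structures.*
- *The pair $(a_0,w_1)$ is not stably homotopic to $(a',w')$, nor to any pull-back of $(a',w')$ by a diffeomorphism.*
- *If $(a,w)$ is stably homotopic to $(a_0,w_1)$, then the two Reeb flows are smoothly orbit equivalent, and there is no point of $Y$ where $da$ is a multiple of $w$.*

Cardona and Gironella [CG] call a stable homotopy class *regular* if it contains a pair with $da$ a non-zero constant multiple of $w$ on some open set. They note that all classes in dimension three are regular, and they leave open whether this is so in general. The third bullet shows that it is not.

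**Theorem 2**: *Let $N$ be a closed, oriented hyperbolic 3-manifold. Then $N\times S^2$ has infinitely many stable homotopy classes whose 2-forms lie in one homotopy class of Hamiltonian structures.*

**Theorem 3**: *Suppose that $n=2$ or that $n\geq 3$ is odd. The product of $Y$ with an interval has a symplectic form and two smoothly isotopic stable hypersurfaces that are not joined by any smooth family of hypersurfaces with stabilizing 1-forms.*

The arXiv version of [CV] proposes an obstruction to stable homotopy in dimension three, conditional on the foundations of symplectic field theory. Cieliebak, Frauenfelder and Paternain [CFP2] obstruct stable homotopies of hypersurfaces that obey an extra tameness condition. I know of no earlier unconditional counterexample to the h-principle. The present paper says nothing about dimension three or about exact $w$. Nor does it decide whether stable homotopy classes are always discrete, which is another question in [CV].

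One ingredient is a device of Kutluhan, Lee and Taubes [KLT]. They need a stable Hamiltonian structure on a 3-manifold with the class of $w$ prescribed and the orbits under control. They take a primitive of $w$ with poles along some closed orbits, and they cut it off in tubes where the radius is a first integral; see Lemma 1.2, (1.15) and (1.16) in [KLT]. The class of $w$ is then carried by a second invariant form, $w-da$, which lives in the tubes. Section 2 extends this device to all dimensions and so produces $(a',w')$. The later sections prove the rigidity of $(a_0,w_1)$. When hyperbolicity forbids first integrals, a second invariant form must be spread evenly over the manifold, and its presence then determines the flow.

The paper is arranged as follows.

1. THE MANIFOLD $Y$ AND ITS STANDARD STRUCTURES.
 The homogeneous examples are defined, and the rigidity statement is given as Proposition 1.2.

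2. STRUCTURES WITH THE CLASS OF $w$ IN INVARIANT TUBES.
 The device from [KLT] is extended to higher dimensions.

3. A TRANSVERSE METRIC AND CONNECTION.
 These are extracted from the pair $(w,da)$.

4. THE STANDARD STRUCTURES FORM AN OPEN SET.

5. THE STANDARD STRUCTURES FORM A CLOSED SET.

6. PROOFS OF THE THEOREMS.

Two conventions are used. Convergence means $C^\infty$ convergence on compact sets unless stated otherwise. The letter $C$ denotes a positive constant that does not depend on the index of a sequence.

**Acknowledgements**

The five-dimensional homogeneous example is the one used in [CFP1] to show that stability is not an open condition; that paper is the closest antecedent of this one. The vanishing of invariant tensors by weight, and its use to get local homogeneity, go back to Kanai [Ka] and to Benoist, Foulon and Labourie [BFL]. The holomorphic nature of the Anosov splitting in Section 3c is modeled on Ghys [Gh]. The three-dimensional case of Section 2 is essentially in [CV] as well.

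## 1. The manifold $Y$ and its standard structures

### a) The manifold

If $n$ is even, let $\mathbb H$ be real hyperbolic space of dimension $m=(n+4)/2$. If $n$ is odd, let $\mathbb H$ be complex hyperbolic space of complex dimension $m=(n+1)/2$. Let $G$ be the identity component of the isometry group. Its Lie algebra $\mathfrak g$ is simple.

Fix $X\in\mathfrak g$ generating the translations along a geodesic. Scale $X$ so that $\operatorname{ad}X$ has eigenvalues $0,\pm1$, and also $\pm2$ in the complex case. Scale the metric on $\mathbb H$ so that these translations have unit speed. Let $B$ be the multiple of the Killing form with $B(X,X)=1$, and let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}X$.

One has $\mathfrak g_0=\mathbb RX\oplus\mathfrak m$, where $\mathfrak m$ is $\mathfrak{so}(m-1)$ or $\mathfrak u(m-1)$ and acts on $\mathfrak g_1$ by the standard representation. In the real case, let $Z\in\mathfrak m$ generate the unit speed rotation of a 2-plane in $\mathfrak g_1$. In the complex case, let $Z$ act on $\mathfrak g_1$ as multiplication by $i$.

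Set $\xi=X+Z$, and let $\mathfrak h$ and $\mathfrak n$ be the kernel and image of $\operatorname{ad}\xi$. Then $\mathfrak g=\mathfrak h\oplus\mathfrak n$ and $\mathfrak h=\mathbb RX\oplus\mathfrak k$. Here $\mathfrak k$ is the Lie algebra of a compact subgroup $K$, which is $SO(2)\times SO(m-3)$ or $U(m-1)$. The eigenvalues $\mu$ of $\operatorname{ad}\xi$ on $\mathfrak n\otimes\mathbb C$ are

$$
\begin{cases}\pm(1+i),\ \pm(1-i)& n=2,\\ \pm(1+i),\ \pm(1-i),\ \pm2& n\text{ odd},\\ \pm(1+i),\ \pm(1-i),\ \pm1,\ \pm i& n\ge4\text{ even}.\end{cases}\tag{1.1}
$$

The eigenspaces are denoted by $\mathfrak n_\mu$.

Fix a torsion free, cocompact lattice $\Gamma\subset G$; such lattices exist by [Bo]. Define
$$Y=\Gamma\backslash G/K .$$
This closed manifold has dimension $2n+1$. Its universal cover is $G/K$, because the latter retracts onto $SO(m)/(SO(2)\times SO(m-3))$ or onto $S^{2m-1}$, and these are simply connected.

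Right multiplication by $\exp(tX)$ defines a flow $\varphi_t$ with generator $v_0$. Its orbits in $G/K$ project to unit speed geodesics in $\mathbb H$. They are the fibers of the projection
$$\pi:G/K\to\mathcal O=G/H,\qquad H=\exp(\mathbb RX)K.$$
When $n=2$ or $n$ is odd, $Y$ is the unit tangent bundle of $\Gamma\backslash\mathbb H$ and $\varphi_t$ is the geodesic flow.

### b) The standard structures

Let $\zeta$ lie in the center of $\mathfrak h$. The differential of the left invariant 1-form $B(\zeta,\cdot)$ descends to the closed, $G$-invariant 2-form on $\mathcal O$ given by

$$w^\zeta(u,u')=-B([\zeta,u],u'),\qquad u,u'\in\mathfrak n.\tag{1.2}$$

The induced form on $Y$ is given the same name. The 1-form $B(X,\cdot)$ itself descends to a form $a_0$ on $Y$, with $da_0=w^X$. Set
$$w_r=w^{rX+Z}=r\,da_0+w^Z .$$
Let $I=\mathbb R$ if $n=2$, and $I=(0,\infty)$ otherwise. Orient $Y$ by $a_0\wedge w_1^n$. By (1.1), the pair $(a_0,w_r)$ is a stable Hamiltonian structure with Reeb field $v_0$ for each $r\in I$.

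**Lemma 1.1**:

- *If $\beta$ is a closed 1-form on $Y$, then $\beta(v_0)$ has mean zero for the Haar measure.*
- *The form $w^\zeta$ is exact on $Y$ if and only if $\zeta\in\mathbb RX$.*
- *The class of $w^Z$ is a real multiple of an integral class.*

*Proof of Lemma 1.1*: Let $\beta$ be a closed 1-form on $\Gamma\backslash G$. Then $\beta([U,U'])=U\beta(U')-U'\beta(U)$ has mean zero for all $U,U'\in\mathfrak g$. As $\mathfrak g=[\mathfrak g,\mathfrak g]$, every function $\beta(U)$ has mean zero. This gives the first bullet.

Suppose that $\zeta$ is central in $\mathfrak k$ and that $w^\zeta=d\gamma$ on $Y$. The closed form $B(\zeta,\cdot)-\gamma$ on $\Gamma\backslash G$ has the constant value $B(\zeta,\zeta)$ on $\zeta$. Since $B$ is definite on $\mathfrak k$, it follows that $\zeta=0$.

Finally, $B(Z,\cdot)$ is a multiple of a connection form on the circle bundle associated to a character of $K$. The character is the projection to $SO(2)$ or the determinant. ∎

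Let $\mathcal S$ denote the space of stable Hamiltonian structures on $Y$ with $[w]=[w_1]$, in the $C^\infty$ topology. An element of $\mathcal S$ is said to be *standard* when

$$w=\Phi^*w_r\quad\text{and}\quad a=c\,\Phi^*(a_0+\beta),\tag{1.3}$$

where $\Phi$ is a diffeomorphism homotopic to the identity, $r\in I$, $c>0$, and $\beta$ is closed. The function $1+\beta(v_0)$ is then nowhere zero and has mean 1, so it is positive.

**Proposition 1.2**: *The standard structures form an open and closed subset of $\mathcal S$.*

This proposition is proved in Sections 3–5.

### c) Transverse geometry

This subsection has three parts.

*Part 1*: Given a stable Hamiltonian structure, set $\nu=TY/\mathbb Rv$. A tensor or connection on $\nu$ is *basic* if, in each flow box, it is pulled back from the local space of orbits. Lie brackets, covariant derivatives, torsion and curvature are computed on these local orbit spaces.

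The forms $w$ and $da$ are basic. So is the endomorphism $A$ of $\nu$ defined by $da=w(A\,\cdot,\cdot)$. For the structure (1.3), $A$ acts on the subbundle corresponding to $\mathfrak n_{j+il}$ as multiplication by

$$\frac{cj}{rj+il}.\tag{1.4}$$

Two eigenvalues in (1.1) give the same number in (1.4) only when they agree up to sign. The non-real number $c/(r+i)$ is an eigenvalue of $A$ at every point.

*Part 2*: The space $\mathcal O$ has the invariant pseudo-Riemannian metric $B$, and it has the canonical connection $\nabla^0$ of the decomposition $\mathfrak h\oplus\mathfrak n$. The following facts are in Chapter X of [KN]. The connection $\nabla^0$ is complete, and every $G$-invariant tensor is parallel. Its torsion and curvature are

$$T_0(u,u')=-[u,u']_{\mathfrak n},\qquad R_0(u,u')=-\operatorname{ad}\big([u,u']_{\mathfrak h}\big).\tag{1.5}$$

The Levi-Civita connection of $B$ is $\nabla^0-\frac12T_0$.

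**Lemma 1.3**: *The algebra $\mathfrak h$ acts faithfully on $\mathfrak n$. Its image in $\mathfrak{gl}(\mathfrak n)$ equals the span of the operators $R_0(u,u')$, and it also equals the annihilator of the pair $(T_0,R_0)$.*

*Proof of Lemma 1.3*: The kernel of the action is an ideal in $\mathfrak g$, and so is $\mathfrak n+[\mathfrak n,\mathfrak n]$. Simplicity gives the first two assertions.

An endomorphism that annihilates $(T_0,R_0)$ normalizes the span of the curvature operators. It therefore extends to a derivation of $\mathfrak g$ that preserves $\mathfrak h$ and $\mathfrak n$. This derivation is $\operatorname{ad}U$ for some $U$. Since $[U,\xi]\in\mathfrak h\cap\mathfrak n=0$, the element $U$ is in $\mathfrak h$. ∎

*Part 3*: The Cartan–Ambrose–Hicks theorem ([KN], Section VI.7) concerns manifolds with parallel torsion and curvature. It says that a linear isomorphism of tangent spaces that matches these tensors is the differential of a unique local affine map. The map extends globally when both manifolds are complete and simply connected.

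Let $\operatorname{Aff}$ denote the group of affine diffeomorphisms of $(\mathcal O,\nabla^0)$. The stabilizer of the base point $o$ is then the real algebraic group of linear maps preserving $(T_0,R_0)$. By Lemma 1.3, $\operatorname{Aff}$ has identity component $G$, and it has finitely many components.

Now fix a stable Hamiltonian structure on $Y$ and a point $y\in G/K$. Let $\nabla$ be a basic connection with parallel torsion and curvature, and let $f:\nu_y\to\mathfrak n$ be a linear isomorphism that carries these tensors to $(T_0,R_0)$. The local orbit spaces then have affine charts in $\mathcal O$, with transition maps in $\operatorname{Aff}$. Continuation gives a *developing map*
$$\delta:G/K\to\mathcal O,\qquad \delta(y)=o,\quad d\delta_y=f.$$
It is constant on the Reeb orbits, and it is equivariant for a *holonomy* homomorphism $\Gamma\to\operatorname{Aff}$. Two developing maps for the same connection differ by an element of $\operatorname{Aff}$.

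The pair $(\delta,d\delta)$ is found along any path by solving an ordinary differential equation. Hence the developing maps and holonomies converge when the Reeb fields, the connections and the maps $f$ converge to data of the same sort.

## 2. Structures with the class of $w$ in invariant tubes

The closed orbits that carry the poles in [KLT] are replaced here by contact submanifolds of codimension two. These are supplied by a theorem of Ibort, Martínez-Torres and Presas [IMP]: on a closed, cooriented contact manifold of dimension at least three, the Poincaré dual of the first Chern class of any complex line bundle is represented by a closed contact submanifold.

**Proposition 2.1**: *Let $M$ be a closed manifold with a cooriented contact structure, and let $L\to M$ be a complex line bundle. There is a contact form $\alpha$ for this structure and a closed 2-form $F$ representing $c_1(L)$ with the following properties.*

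- *The Reeb field of $\alpha$ lies in the kernel of $F$.*
- *The form $F$ vanishes on a non-empty open set.*

*Proof of Proposition 2.1*: The proof is by induction on the dimension. Take $F=0$ in dimension one.

In higher dimensions, let $S$ be a contact submanifold dual to $c_1(L)$. Its normal bundle is $L|_S$. Induction supplies a contact form $\alpha_S$ on $S$, and a unitary connection on $L|_S$ whose curvature has the Reeb field $v_S$ in its kernel. Let $\rho$ be the fiber radius on $L|_S$, and let $\theta$ be the angular form of the connection.

The form $\alpha_S\pm\rho^2\theta$ is smooth, and it is a contact form near the zero section. Choose the sign on each component of $S$ to match the orientation of the symplectic normal bundle. The contact neighborhood theorem ([Ge], Theorem 2.5.15) identifies the kernel of this form with the given contact structure near $S$. Thus there is a contact form $\alpha$ on $M$ that equals $\alpha_S\pm\rho^2\theta$ on some tube $\rho<\varepsilon$. On this tube,
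$$d\alpha=d\alpha_S\pm2\rho\,d\rho\wedge\theta\pm\rho^2d\theta .$$
The horizontal lift of $v_S$ is annihilated by $d\rho$ and $\theta$, and it is in the kernels of $d\theta$ and $d\alpha_S$. It is therefore the Reeb field of $\alpha$.

Let $\chi(\rho)$ equal 1 near $\rho=0$ and equal 0 where $\rho\ge\varepsilon/2$. The form
$$F=-\tfrac1{2\pi}\,d\big(\chi(\rho)\,\theta\big)$$
extends smoothly across $S$ and by zero outside the tube. It is a Thom form, so it represents $c_1(L)$. It has both of the required properties. ∎

**Corollary 2.2**: *Fix a cooriented contact structure on $Y$ that induces the given orientation. There is a contact form $\alpha$ for it and a closed 2-form $F$ such that $(\alpha,\,t\,d\alpha+F)$ is in $\mathcal S$ for all large $t$. No pull-back of this pair by a diffeomorphism is standard.*

*Proof of Corollary 2.2*: By Lemma 1.1 and Proposition 2.1, a multiple of a suitable version of $F$ represents $[w_1]$. Rename this multiple $F$. For large $t$, the form $t\,d\alpha+F$ has rank $2n$, and its kernel is that of $d\alpha$. The endomorphism $A$ is $1/t$ times the identity where $F=0$. A standard structure has a non-real eigenvalue everywhere. ∎

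## 3. A transverse metric and connection

Let $(a_k,w_k)_{k\geq 2}$ be a sequence in $\mathcal S$ that converges to $(a_\infty,w_\infty)\in\mathcal S$. The subscript $k$ always labels this sequence; the model forms carry the subscripts $1$, $r$ or $r_k$. Proposition 1.2 concerns two situations.

- **Case O**: The limit is standard. The goal is to prove that some term is standard. After a pull-back, assume that the limit is given by (1.3) with $\Phi$ the identity.
- **Case C**: Each term is standard, with data $(\Phi_k,r_k,c_k,\beta_k)$. The goal is to prove that the limit is standard.

Subsequences can be taken freely in both cases. The bundles $\nu^k=TY/\mathbb Rv_k$ are identified with $\ker a_\infty$ when discussing convergence.

### a) Two preliminary lemmas

**Lemma 3.1**: *In Case C, there is a subsequence with $r_k\to r\in I$ and $c_k\to c>0$. Moreover, every $\varphi_t$-invariant probability measure $\sigma$ obeys*

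$$\int\big(1+\beta_k(v_0)\big)\,d\sigma\ \ge\ C^{-1}.\tag{3.1}$$

*Proof of Lemma 3.1*: The map $\Phi_k$ has a lift to $G/K$ that commutes with $\Gamma$, and this lift moves points a bounded distance. Take a segment of a $v_0$-orbit of duration $t$. Its preimage under the lift is a segment of a $v_k$-orbit. The endpoints of the latter project to points of $\mathbb H$ at distance at least $t-C_k$, with $C_k$ independent of the segment. The fields $v_k$ are uniformly bounded, so the duration of the preimage obeys
$$c_k\int_0^t\big(1+\beta_k(v_0)\big)\circ\varphi_s\,ds\ \ge\ C^{-1}(t-C_k).$$
Integrate against $\sigma$, divide by $t$ and let $t\to\infty$. The result is

$$c_k\int\big(1+\beta_k(v_0)\big)\,d\sigma\ \ge\ C^{-1}.\tag{3.2}$$

With $\sigma$ the Haar measure, this says that $c_k\ge C^{-1}$.

Lemma 1.1 also gives $\int a_k\wedge w_k^n=c_k\int a_0\wedge w_{r_k}^n$. The left side is bounded, while $\int a_0\wedge w_r^n$ is a non-constant polynomial in $r$. Hence the numbers $r_k$ are bounded.

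The endomorphisms $A_k$ converge, so their eigenvalues are bounded. One eigenvalue is $c_k/(r_k+i)$, and so the numbers $c_k$ are bounded. When $n\ge3$, another is $c_k/r_k$, and so $r_k\ge C^{-1}$. Finally, (3.1) follows from (3.2) and the upper bound on $c_k$. ∎

Let $\nu_j$ denote the subbundle of $TY/\mathbb Rv_0$ defined by $\mathfrak n\cap\mathfrak g_j$.

**Lemma 3.2**: *In Case O, suppose that $\nu^k=\bigoplus_j\nu^k_j$ are continuous basic splittings that converge uniformly to $\bigoplus_j\nu_j$. Give $\nu_j^k$ the weight $j$ and its dual the weight $-j$. If $k$ is large, then a continuous basic tensor with at most nine indices has no component of non-zero total weight.*

*Proof of Lemma 3.2*: Use a metric on $Y$ that comes from a $G$-invariant Riemannian metric. The map $\varphi_1$ multiplies lengths in $\nu_j$ by $e^{-j}$. The fields $v_k/a_0(v_k)$ converge to $v_0$. For large $k$, their time-one maps multiply lengths in $\nu^k_j$ by factors between $e^{-j-1/10}$ and $e^{-j+1/10}$.

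A component of non-zero weight is invariant under this map. Either the map or its inverse multiplies the supremum norm of the component by at most $e^{-1/10}$. So the component is zero. ∎

The next proposition is the main result of the section. It is proved in Section 3b when $n\ge3$ and in Section 3c when $n=2$.

**Proposition 3.3**: *After passing to a subsequence, there are smooth, non-degenerate, symmetric basic forms $g_k$ on $\nu^k$ that converge to a non-degenerate form $g_\infty$. In Case O, $g_\infty=B$. In Case C, $g_k=\Phi_k^*B$.*

Non-degeneracy of the limit needs no separate argument. In Case C, the determinant of $w_k^{-1}g_k$ is the constant determinant of $w_{r_k}^{-1}B$, and this has a non-zero limit by Lemma 3.1.

### b) The metric when $n\ge3$

In both cases, the eigenvalues of $A_\infty$ are the constants (1.4). They are labeled by the pairs $\ell=\{\pm\mu\}$ from (1.1). Contour integrals around these constants define smooth basic projections $P_\ell$ on $\nu^k\otimes\mathbb C$, and these converge as $k\to\infty$. Set

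$$b_u(u')=\sum_{\ell_1,\ell_2,\ell_3\ \text{distinct}}P_{\ell_3}\big[P_{\ell_1}u,\,P_{\ell_2}u'\big],\qquad g'(u,u')=\operatorname{trace}(b_u\,b_{u'}).\tag{3.3}$$

The bracket is that of vector fields on a local orbit space. The expression $b$ is a tensor because the three labels are distinct. Thus $g'$ is a basic symmetric form, and it converges as $k\to\infty$.

Consider $g'$ for the homogeneous structure. The projections are then $\nabla^0$-parallel, so $b$ is a sum of components of $-T_0$. No eigenvalue in (1.1) is twice another. It follows that these are all the components, which is to say that $b_u(u')=[u,u']_{\mathfrak n}$.

The form $g'$ is invariant under the automorphisms of $\mathfrak g$ that fix $\xi$. So it pairs $\mathfrak n_\mu$ only with $\mathfrak n_{-\mu}$. Each $\mathfrak n_\mu$ is irreducible for these automorphisms, since it is either a line or a standard representation of $O(m-3)$ or $U(m-1)$, up to duality. By Schur's lemma, $g'=\kappa_\ell B$ on $\mathfrak n_\mu\oplus\mathfrak n_{-\mu}$, with $\kappa_\ell$ independent of $r$ and $c$.

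The constants $\kappa_\ell$ are positive. To see this, let $\tau$ be the conjugate linear extension of a Cartan involution with $\tau X=-X$ and $\tau Z=Z$. It maps $\mathfrak n_\mu$ to $\mathfrak n_{-\mu}$. The adjoint of $b_u$ for the Hermitian metric $-B(\cdot,\tau\,\cdot)$ is $-b_{\tau u}$. Therefore
$$\kappa_\ell\,|u|^2=|b_u|^2\qquad\text{for }u\in\mathfrak n_\mu .$$
In the complex case, $[\mathfrak n_{1+i},\mathfrak n_{1-i}]=\mathfrak n_2$. In the real case, $[\mathfrak n_1,\mathfrak n_{\pm i}]=\mathfrak n_{1\pm i}$. Every label occurs in one of these relations, and $B(b_uu',u'')$ is totally antisymmetric. So no $\kappa_\ell$ is zero.

The forms $g_k=\sum_\ell\kappa_\ell^{-1}g'(P_\ell\,\cdot,P_\ell\,\cdot)$ are real, since conjugation permutes the terms. They satisfy Proposition 3.3. ∎

### c) The metric when $n=2$

There are only two labels when $n=2$, so (3.3) gives zero. Complex analysis takes its place. The argument has three steps.

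Step 1: The equation $(da-zw)^2=0$ is quadratic in $z$. After division by $w^2$, its coefficients are basic functions. Suppose that they are constant and that the roots $z,\bar z$ are not real. Then $\Omega=da-zw$ is closed, $\Omega^2=0$, and $\Omega\wedge\bar\Omega\ne0$. The kernel of $\Omega$ in $\nu\otimes\mathbb C$ is involutive and complementary to its conjugate. It defines a complex structure $J$ on the local orbit spaces, and $J$ is a linear combination of $A$ and the identity.

If such structures $J_k$ converge, then any uniformly bounded sequence of basic, $J_k$-holomorphic endomorphisms of $\nu^k$ has a smoothly convergent subsequence. This follows from interior elliptic estimates for the operators $\bar\partial_{J_k}$, whose coefficients converge.

Step 2: Consider Case O. For large $k$, the flow of $v_k/a_0(v_k)$ is Anosov. Its splitting $\nu^k=\nu_1^k\oplus\nu^k_{-1}$ converges uniformly to that of the geodesic flow, and its rates are within $1/10$ of $\pm1$. The graph transforms that define the two subbundles contract fibers by a factor at most $e^{-1.8}$, while the base map and its inverse have Lipschitz constant at most $e^{1.1}$. The $C^r$ section theorem ([HPS], Theorem 3.5) gives a $C^1$ invariant section when the product of these factors is less than 1. So the splitting is $C^1$.

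Lemma 3.2 now says that basic tensors with one or three indices vanish, since all of their components have odd weight. In particular, basic functions are constant. Step 1 therefore applies and gives $J_k$. This tensor has weight zero, so it preserves the splitting.

Let $D_k$ be the endomorphism that equals $\pm1$ on $\nu^k_{\pm1}$. Then $\bar\partial D_k$ is a continuous basic tensor with three indices, and so it is zero. Thus $D_k$ is holomorphic. By Step 1, it converges smoothly to $\operatorname{ad}X$. Set
$$g_k=-c^{-1}da_k(D_k\,\cdot,\cdot).$$
This form is symmetric because $da_k$ has weight zero, and it converges to $B$ by (1.2).

The same argument, applied to the geodesic flow itself, shows that $\operatorname{ad}X$ is holomorphic.

Step 3: Consider Case C. The roots in Step 1 are $c_k/(r_k\pm i)$. By Lemma 3.1 they have non-real limits, so the structures $J_k$ converge. Let $D_k=\Phi_k^*\operatorname{ad}X$. This is holomorphic, $D_k^2=1$, and $\Phi_k^*B=-c_k^{-1}da_k(D_k\,\cdot,\cdot)$. It is enough to prove that the sequence $D_k$ is uniformly bounded.

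Suppose not. Then a subsequence of $D_k/\sup|D_k|$ converges to a basic holomorphic endomorphism $E\neq0$ with $E^2=0$.

Let $\varphi^k_t$ be the flow of $v_k$, and let $\sigma_k$ be the probability measure defined by $a_k\wedge w_k^2$. The geodesic flow is ergodic and $\beta_k(v_0)$ has mean zero. So the top Lyapunov exponent of $\varphi^k_t$ is $1/c_k$ almost everywhere. By subadditivity,
$$\frac1t\int\log\big\|d\varphi_t^k|_{\nu^k}\big\|\,d\sigma_k\ \ge\ \frac1{c_k}\qquad\text{for all }t>0 .$$
This inequality passes to the limit. Hence $\varphi^\infty_t$ has a positive Lyapunov exponent on a set of positive measure.

The linearized flow is complex linear and preserves volume. At almost every point of this set, Oseledets' theorem therefore splits $\nu^\infty$ into two complex lines. One consists of the vectors that decay in forward time, and the other of those that decay in backward time. Since $E$ is bounded and invariant, it preserves both lines. Since $E^2=0$, it vanishes at these points.

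A holomorphic section that vanishes on a set of positive measure in the connected manifold $Y$ is identically zero. This contradicts $E\ne0$. ∎

### d) The connection

Let $t_k=(1-r)/c$ in Case O, and let $t_k=(1-r_k)/c_k$ in Case C. Define a basic endomorphism $W_k$ by

$$w_k+t_k\,da_k=-g_k(W_k\,\cdot,\cdot).\tag{3.4}$$

In Case O, the limit $W_\infty$ is $\operatorname{ad}\xi$. In Case C, each $W_k$ is $\Phi_k^*\operatorname{ad}\xi$. In both cases, the eigenvalues of $W_\infty$ are those in (1.1). Let $Q_\mu$ denote the spectral projections of $W_k$ given by contour integrals around these numbers. Define

$$\nabla^k=\sum_\mu Q_\mu\circ\nabla^{g_k}\circ Q_\mu,\tag{3.5}$$

where $\nabla^{g_k}$ is the Levi-Civita connection on the local orbit spaces. These are real basic connections, and they converge.

For the homogeneous structure, (3.5) is $\nabla^0$. Indeed, the Levi-Civita connection is $\nabla^0-\frac12T_0$, and $Q_\mu[u,Q_\mu u']=0$ for all $u\in\mathfrak n$. Thus $\nabla^\infty=\nabla^0$ in Case O, and $\nabla^k=\Phi_k^*\nabla^0$ in Case C.

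One more map is needed in the next two sections. Given $x\in G/K$ and $q\in\mathcal O$, the orbit $\pi^{-1}(q)$ projects bijectively to a geodesic in $\mathbb H$. Let $\Pi(x,q)$ be the point of this orbit whose image in $\mathbb H$ is nearest to the image of $x$. The map $\Pi$ is smooth and $G$-equivariant, and

$$\pi(\Pi(x,q))=q,\qquad \Pi(x,\pi(x))=x.\tag{3.6}$$

## 4. The standard structures form an open set

This section treats Case O. The argument has four steps, and $k$ is large throughout.

Step 1: This step modifies $\nabla^k$ so that all smooth basic tensors with at most four indices are parallel.

Let $\nu^k_j$ be the real subbundle given by the sum of the $Q_\mu$ with $\operatorname{Re}\mu=j$. Lemma 3.2 applies to this splitting, and $\nabla^k$ preserves it. Let $\Theta$ be a smooth basic tensor with at most four indices. It has weight zero, and so does $\nabla^k_u\Theta$ for any $u$. Lemma 3.2, applied to the tensor $\nabla^k\Theta$, then gives

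$$\nabla^k_u\Theta=0\qquad\text{for }u\in\nu^k_j,\ j\ne0.\tag{4.1}$$

No modification is needed when $\nu_0=0$.

Otherwise, let $L:\nu^k_1\otimes\nu^k_{-1}\to\nu^k_0$ be the tensor given by the $\nu^k_0$ component of the Lie bracket. Let $R$ be the curvature of $\nabla^k$. For $u\in\nu^k_1$ and $u'\in\nu^k_{-1}$, equation (4.1) gives

$$R(u,u')\,\Theta=-\nabla^k_{L(u\otimes u')}\Theta.\tag{4.2}$$

Use $g_k$ to identify $\nu^k_1\otimes\nu^k_{-1}$ with $\operatorname{End}(\nu_1^k)$. Let $L^*$ be the adjoint of $L$ for the trace form and $g_k$.

In the homogeneous case, $L^*z$ is the restriction of $\operatorname{ad}z$ to $\mathfrak g_1$. This is a non-zero skew matrix when $z\ne0$, so $LL^*$ is invertible. The same then holds for large $k$. Set $L^\dagger=L^*(LL^*)^{-1}$, and define
$$\hat\nabla^k_z=\nabla^k_z+R(L^\dagger z_0),$$
where $z_0$ is the $\nu_0^k$ component of $z$. By (4.1) and (4.2), $\hat\nabla^k\Theta=0$.

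In the homogeneous case, the added term is a map from $\mathfrak n\cap\mathfrak g_0$ to $\mathfrak h$ that commutes with $\operatorname{ad}\xi$. It is zero, because $\operatorname{ad}\xi$ is invertible on the first space and zero on the second. Thus $\hat\nabla^k$ converges to $\nabla^0$.

The torsion $T_k$ and curvature $R_k$ of $\hat\nabla^k$ are basic, so they are parallel. So are $w_k$ and $da_k$.

Step 2: Let $y\in G/K$ be the identity coset, and identify $V=\nu^k_y$ with $\mathfrak n$. Let $\mathfrak h_k\subset\mathfrak{gl}(V)$ be the span of the operators $R_k(u,u')$. It annihilates every parallel tensor, so it lies in the annihilator of $(T_k,R_k)$.

By Lemma 1.3 and semicontinuity, the span has dimension at least $\dim\mathfrak h$, and the annihilator has dimension at most $\dim\mathfrak h$. They are therefore equal, and $\mathfrak h_k$ converges to $\mathfrak h$. Define a bracket on $\mathfrak g^k=\mathfrak h_k\oplus V$ by

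$$[P,P']=PP'-P'P,\qquad[P,u]=Pu,\qquad[u,u']=-R_k(u,u')-T_k(u,u').\tag{4.3}$$

The Bianchi identities give the Jacobi identity, as observed by Nomizu [No]. These brackets converge to that of $\mathfrak g$.

A semisimple Lie algebra is rigid: any nearby Lie bracket is isomorphic to it by a linear map near the identity [NR]. So there are isomorphisms $\psi_k:\mathfrak g^k\to\mathfrak g$ that converge to the identity.

Step 3: Let $\varpi$ be a closed, parallel basic 2-form. It is $\mathfrak h_k$-invariant, and the cyclic sum of $\varpi(T_k(u,u'),u'')$ is zero. Its extension by zero on $\mathfrak h_k$ is therefore a 2-cocycle on $\mathfrak g^k$. By Whitehead's lemmas, $\psi_k$ carries this cocycle to $-B(\zeta,[\cdot,\cdot])$ for a unique $\zeta\in\mathfrak g$. The kernel of the latter form is the centralizer of $\zeta$.

Apply this to the form in (3.4), which is non-degenerate on $V$. The result is a sequence $\xi_k\to\xi$ such that $\operatorname{ad}\xi_k$ has kernel $\psi_k(\mathfrak h_k)$ and image $\psi_k(V)$.

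The subspace $\mathfrak h$ is transverse at $\xi$ to the adjoint orbit of $\xi$. After composing $\psi_k$ with inner automorphisms that converge to the identity, one can assume that $\xi_k\in\mathfrak h$. Then $\operatorname{ad}\xi_k$ preserves $\mathfrak h$ and $\mathfrak n$, and it is invertible on $\mathfrak n$. A count of dimensions gives
$$\psi_k(\mathfrak h_k)=\mathfrak h,\qquad\psi_k(V)=\mathfrak n.$$

Thus $f_k=\psi_k|_V$ carries $(T_k,R_k)$ to $(T_0,R_0)$, and $f_k$ converges to the identity. It carries $w_k$ and $da_k$ to $w^{\zeta_k}$ and $w^{\zeta_k'}$ for some $\zeta_k$ and $\zeta_k'$. These elements commute with $\mathfrak h$, and so they lie in its center. They converge to $rX+Z$ and $cX$.

Step 4: Section 1c now supplies developing maps $\delta_k$ that converge to $\pi$. Their holonomies converge to the inclusion of $\Gamma$ in $G$. As $\Gamma$ is finitely generated and $G$ is open in $\operatorname{Aff}$, the holonomies take values in $G$.

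Weil's theorem [W] applies to a cocompact lattice in a non-compact simple Lie group that is not locally isomorphic to $SL_2(\mathbb R)$. It says that each homomorphism near the inclusion is conjugate to the inclusion by an element near the identity. Compose $\delta_k$ with such an element. The maps $\delta_k$ are then $\Gamma$-equivariant, and they still converge to $\pi$.

By (3.6), the maps $x\mapsto\Pi(x,\delta_k(x))$ descend to maps $\Phi_k:Y\to Y$ that converge to the identity. They are diffeomorphisms for large $k$. Parallel forms that agree at $y$ agree everywhere, so
$$w_k=\Phi_k^*w^{\zeta_k},\qquad da_k=\Phi_k^*w^{\zeta'_k}.$$
The first form is cohomologous to $w^Z$, and the second is exact. Lemma 1.1 gives $\zeta_k=r_kX+Z$ and $\zeta_k'=c_kX$, with $r_k\to r$ and $c_k\to c$. Hence $(a_k,w_k)$ is standard. ∎

## 5. The standard structures form a closed set

This section treats Case C. Let $\delta_k:G/K\to\mathcal O$ be the composition of $\pi$ with the lift of $\Phi_k$ that commutes with $\Gamma$. This is a $\Gamma$-equivariant developing map for $\nabla^k$. No bound on $\Phi_k$ is assumed, so the main task is to prove that the maps $\delta_k$ have a convergent subsequence. The argument has four steps.

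Step 1: Fix $y\in G/K$ and set $V=\nu^\infty_y$. Let $T_k$ and $R_k$ denote the torsion and curvature of $\nabla^k$. They converge, and their limits are parallel for $\nabla^\infty$.

Let $\mathfrak h_k\subset\mathfrak{gl}(V)$ be the span of the curvature operators. The algebra $\mathfrak g^k=\mathfrak h_k\oplus V$, with the bracket (4.3), is isomorphic to $\mathfrak g$. The isomorphism takes $\mathfrak h_k$ to $\mathfrak h$, $V$ to $\mathfrak n$, and $W_k$ to $\xi$. Pass to a subsequence so that $\mathfrak h_k$ converges in the Grassmannian to some $\mathfrak h_\infty$. Then (4.3) makes $\mathfrak g^\infty=\mathfrak h_\infty\oplus V$ a Lie algebra.

The Killing form of $\mathfrak g^\infty$ is the limit of the Killing forms of the $\mathfrak g^k$. So it makes $\mathfrak h_\infty$ orthogonal to $V$, and it restricts to $V$ as a non-zero multiple of $g_\infty$. By Proposition 3.3, its kernel lies in $\mathfrak h_\infty$. This kernel is an ideal. If $P$ belongs to it, then $PV\subset V\cap\mathfrak h_\infty=0$, and so $P=0$. Thus $\mathfrak g^\infty$ is semisimple.

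Step 2: Rigidity of semisimple Lie algebras gives isomorphisms $\psi_k:\mathfrak g^k\to\mathfrak g^\infty$ that converge to the identity. The elements $\psi_k(W_k)$ are semisimple, they lie in one orbit of $\operatorname{Aut}(\mathfrak g^\infty)$, and they converge to $W_\infty$.

Orbits of semisimple elements are closed [BH]. So $W_\infty$ is in this orbit, and the orbit map is open onto its image. After composing $\psi_k$ with automorphisms that converge to the identity, one can assume that $\psi_k(W_k)=W_\infty$.

Each $W_k$, the limit included, is central in $\mathfrak h_k$ and invertible on $V$. Hence $\mathfrak h_k$ and $V$ are the kernel and image of $\operatorname{ad}W_k$. It follows that $\psi_k$ preserves $V$ and carries $(T_k,R_k)$ to $(T_\infty,R_\infty)$.

In particular, there is an isomorphism $f_\infty:V\to\mathfrak n$ that carries $(T_\infty,R_\infty)$ to $(T_0,R_0)$. The maps $f_k=f_\infty\circ\psi_k|_V$ do the same for $(T_k,R_k)$, and they converge to $f_\infty$.

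Step 3: By Section 1c, the developing maps defined by the $f_k$ converge. They have the form $h_k\circ\delta_k$ with $h_k\in\operatorname{Aff}$, and their holonomies $\gamma\mapsto h_k\gamma h_k^{-1}$ also converge. Since $\operatorname{Aff}$ has finitely many components, one can pass to a subsequence and multiply by a fixed element so that $h_k\in G$.

Fix $p\in\mathbb H$. Each $\gamma\in\Gamma$ moves the points $h_k^{-1}p$ by a bounded distance. If these points were unbounded, then a limit point at infinity would be fixed by all of $\Gamma$. A cocompact lattice has no such fixed point. So a subsequence of the $h_k$ converges.

It follows that $\delta_k$ converges to a $\Gamma$-equivariant map $\delta_\infty$. The maps $x\mapsto\Pi(x,\delta_k(x))$ descend to maps $F_k:Y\to Y$, and these converge to a map $F_\infty$.

By (3.6), there are functions $u_k$ on $Y$ with $F_k(x)=\varphi_{u_k(x)}(\Phi_k(x))$. So each $F_k$ is homotopic to the identity, and so is $F_\infty$. Moreover $F_k^*a_0=\Phi_k^*a_0+du_k$, and

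$$F_\infty^*w_r=w_\infty,\qquad c\,F_\infty^*da_0=da_\infty.\tag{5.1}$$

Step 4: The map $F_\infty$ need not be injective along the orbits. This step corrects it.

The closed forms $c_k^{-1}a_k-F_k^*a_0$ converge, and they represent the classes $[\beta_k]$. Let $\beta$ be the limit form. The integral in (3.1) depends only on the class of $\beta_k$, so (3.1) also holds for $\beta$ and every invariant probability measure. Consequently, the average of $1+\beta(v_0)$ over every sufficiently long orbit segment is positive. Replace $\beta$ by the cohomologous form $t^{-1}\int_0^t\varphi_s^*\beta\,ds$ with $t$ large. Then $1+\beta(v_0)>0$ everywhere.

The pair $(a_0+\beta,w_r)$ is now a stable Hamiltonian structure. Let $\hat\varphi_t$ be its Reeb flow; it preserves both forms. Since $F_\infty$ is homotopic to the identity, there is a function $u$ with
$$c^{-1}a_\infty-F_\infty^*(a_0+\beta)=du .$$
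Define $\Phi(x)=\hat\varphi_{u(x)}(F_\infty(x))$. By (5.1),
$$\Phi^*w_r=w_\infty,\qquad c\,\Phi^*(a_0+\beta)=a_\infty.$$
Thus $\Phi$ pulls back a volume form to a volume form, and so it is a covering map. It is homotopic to the identity, so it is a diffeomorphism. The limit is standard.

Together with Section 4, this proves Proposition 1.2. ∎

## 6. Proofs of the theorems

### a) Proof of Theorem 1

By Proposition 1.2, every structure that is stably homotopic to $(a_0,w_1)$ is standard. The third bullet follows from (1.3) and from the non-real eigenvalue in (1.4).

Borman, Eliashberg and Murphy [BEM] proved that each almost contact structure on a closed manifold is homotopic to a contact structure. Apply this to $(a_0,w_1)$. Then apply Corollary 2.2 to the resulting contact structure, and set $(a',w')=(\alpha,t\,d\alpha+F)$ with $t$ large. The second bullet follows from that corollary.

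The form $w'$ is homotopic through 2-forms of rank $2n$ to $d\alpha$, and so to $w_1$. It is also cohomologous to $w_1$. McDuff's theorem gives the first bullet. ∎

### b) Proof of Theorem 2

Take $n=2$ and $\Gamma=\pi_1(N)$. A trivialization of $TN$ identifies $Y$ with $N\times S^2$. Let $h:N\to SU(2)$ have degree one and equal the identity outside a ball. Define a diffeomorphism of $Y$ by
$$\Psi(x,p)=(x,h(x)p).$$
The claim is that the pull-backs of $(a_0,w_1)$ by the powers $\Psi^d$, $d\in\mathbb Z$, satisfy the theorem.

The forms $(\Psi^d)^*w_1$ and $w_1$ agree outside the product of the ball with $S^2$. Relative to its boundary, this product has cells only in dimensions 3 and 5. So the two forms are cohomologous. The space of rank four 2-forms on $\mathbb R^5$ has the homotopy type of $SO(5)/U(2)=\mathbb{CP}^3$, whose third and fifth homotopy groups vanish. So the two forms are homotopic through forms of rank four. By McDuff's theorem, they are homotopic as Hamiltonian structures.

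Suppose that two of the pull-backs are stably homotopic. Then $(\Psi^d)^*(a_0,w_1)$ is standard for some $d\ne0$. Let $\Phi$ be as in (1.3). The map $\Psi^d\circ\Phi^{-1}$ takes oriented orbits of the geodesic flow to oriented orbits.

This map has a lift that commutes with $\Gamma$, and the lift moves points a bounded distance. An oriented geodesic in $\mathbb H$ is determined by its endpoints, so the lift preserves each orbit. Hence $\Psi^d\circ\Phi^{-1}$ has the form $x\mapsto\varphi_{u(x)}(x)$, and $\Psi^d$ is homotopic to the identity.

It follows that the map $x\mapsto h(x)^dp$ from $N$ to $S^2$ is null-homotopic. This map is the composition of the Hopf map with the map $h^d:N\to S^3$, which has degree $d$. Lifting the null-homotopy deforms $h^d$ into a Hopf fiber. So $d=0$, a contradiction. ∎

### c) Proof of Theorem 3

For these values of $n$, the form $a_0$ is a contact form, because $\operatorname{ad}X$ is invertible on $\mathfrak n$. Apply Corollary 2.2 to its kernel to get $\alpha=f a_0$ and $F$. Scale $\alpha$ so that $f\ge2$. Write $w^Z-F=d\gamma$. Let $\chi(s)$ equal 0 for $s\le1$ and equal 1 for $s\ge2$.

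If $r$ is large, then
$$r\,d(s\,a_0)+w^Z-d\big(\chi(s)\,\gamma\big)$$
is symplectic on $[\frac12,\,1+\max f]\times Y$. It restricts to the hypersurface $s=1$ as $w_r$, and to the hypersurface $s=f$ as $r\,d\alpha+F$. Both hypersurfaces are stable. They are isotopic because both are graphs over $Y$.

Suppose that a smooth family of hypersurfaces with stabilizing forms joins them. Pull it back to $Y$ to get a stable homotopy, changing the sign of the 1-forms if necessary. The 1-forms that stabilize a given 2-form comprise a convex set. So this homotopy extends to one from $(a_0,w_r)$ to a diffeomorphic image of $(\pm\alpha,\,r\,d\alpha+F)$.

Proposition 1.2 says that the final pair is standard. This is impossible, since its endomorphism $A$ is a real multiple of the identity on an open set. ∎
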